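\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{fed}{Definition}[section]
\newtheorem{thm}[fed]{Theorem}
\newtheorem{lemma}[fed]{Lemma}
\newtheorem{prop}[fed]{Proposition}
\newtheorem{cor}[fed]{Corollary}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}
\title{Negative bundles and Fanos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in each sufficiently large even dimension every finitely presented group is the fundamental group of infinitely many closed symplectic Fano manifolds, none of which has the cohomology ring of a K\"ahler manifold. In particular, simply connected symplectic Fano manifolds need not be K\"ahler and do not form a bounded family. The examples are built from completed negative line bundles, on which a triangular almost complex structure removes the curves of non-positive Chern number.
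\end{abstract}

\maketitle

\section{Introduction}

A closed symplectic manifold $(X,\omega)$ is called \textbf{Fano}, or monotone, if $[\omega]=c_1(TX)$ in $H^2(X;\R)$. Such manifolds have been a standard setting of symplectic topology since Floer's work \cite{floer}. Their algebraic namesakes are very rigid. By Campana \cite{campana} and Koll\'ar--Miyaoka--Mori \cite{kmm}, smooth Fano varieties are simply connected and fall into finitely many families in each dimension. In real dimension four symplectic Fano manifolds are just as rigid, since they are del Pezzo surfaces, see \cite{ohta-ono,mcduff-salamon}. From dimension twelve on there are other examples. Building on Reznikov \cite{reznikov}, Fine and Panov \cite{fine-panov1} showed that twistor spaces of closed hyperbolic manifolds of even dimension at least six are symplectic Fano manifolds.

These twistor spaces differ from Fano varieties because their fundamental groups are infinite. As far as we know, the following questions have remained open. Is every simply connected symplectic Fano manifold K\"ahler? Are there only finitely many simply connected ones in each dimension? Which groups are fundamental groups of symplectic Fano manifolds? Without the Fano condition every finitely presented group occurs by Gompf \cite{gompf}, and the same is true with $c_1=0$ by Fine and Panov \cite{fine-panov2}. In this article we answer the three questions in all sufficiently large dimensions. The first two answers are no, and every finitely presented group occurs.

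Our starting point is an idea of Albers and Frauenfelder \cite{albers-frauenfelder}. The holomorphic spheres in the zero section of a very negative line bundle have negative virtual dimension, and they remove them by adding an off-diagonal term to the almost complex structure. We apply this to projective completions of negative line bundles and to their fibre products. There the zero section contains curves of negative Chern number, which prevent the manifold from being Fano. In \cite{albers-frauenfelder} the off-diagonal term is small and generic. We choose it large, so that the horizontal distribution becomes almost integrable. Then all curves of non-positive Chern number disappear, and $c_1$ becomes a symplectic class. The Floer theory of \cite{albers-frauenfelder} is not needed for this.

We borrow several further ideas. Symplectic forms defined by connections go back to Sternberg and Weinstein \cite{weinstein,gls}. The class $\kappa$ below is, up to normalization, Polterovich's mixed action--Maslov invariant \cite{polterovich}. For the relation between flat Hamiltonian bundles and commutators see Entov \cite{entov}, and for Lefschetz fibrations made from commutators see \cite{ekkos}. Obtaining all groups from the covers of one fixed object is an idea of Panov and Petrunin \cite{panov-petrunin}. The obstruction to being K\"ahler follows Voisin's method \cite{voisin}.

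Our bound on the dimension comes from Banyaga's perfectness theorem and is not explicit. In particular we obtain nothing in dimensions six, eight and ten.

\section{From negative bundles to Fanos}

Cohomology has real coefficients unless stated otherwise. We denote by
$$F=\mathbb{P}\big(\mathcal{O}(-1)\oplus\C\big)\to\CP^1$$
the projective completion of the tautological line bundle. This is the blow-up of $\CP^2$ in one point. It is simply connected and satisfies $\int_Fc_1^2=8$ and $\chi(F)=4$. The circle acts on $F$ by rotating the fibres of $\mathcal{O}(-1)$. We fix an invariant K\"ahler form $\omega_F$ in the class $c_1(TF)$.

An \emph{$F$-bundle} is a smooth bundle $\pi\colon P\to M$ with fibre $F$ and structure group $\mathrm{Symp}(F,\omega_F)$. A \emph{connection} on it is a splitting $TP=\VV\oplus\HH$ into the vertical bundle and a complement whose parallel transport is symplectic. Since $F$ is simply connected, each connection has a \emph{coupling form} $\tau$, see \cite[Chapter 1]{gls} or \cite[Chapter 6]{mcduff-salamon}. This is the unique closed two-form on $P$ which restricts to $\omega_F$ on the fibres, makes $\VV$ and $\HH$ orthogonal, and satisfies $\pi_*\tau^3=0$. The \emph{curvature} at $p\in P$ is
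$$R(p)=\tau|_{\HH_p}\in\Lambda^2T^*_{\pi(p)}M.$$
Both $\tau$ and $R$ are natural under pull-back, and $R=0$ if the connection is flat. We set
$$\kappa(P)=\tfrac{1}{24}\,\pi_*\big(c_1(\VV)^3\big)\in H^2(M).$$
The class $c_1(\VV)-[\tau]$ vanishes on the fibre. As $H^1(F)=0$, it is pulled back from $M$. Taking the cube of $c_1(\VV)$ and integrating over the fibre gives
\begin{equation}\label{kappa}
c_1(\VV)=[\tau]+\pi^*\kappa(P).
\end{equation}

For a hermitian line bundle $L\to M$ with $e=c_1(L)$ we consider the line bundle
$$E=L^{-1}\boxtimes\mathcal{O}(-1)\to M\times\CP^1.$$
It is negative if $e$ is a symplectic class. Its completion $P(L)=\mathbb{P}(E\oplus\C)$ is an $F$-bundle over $M$ with structure group the circle. Let $y$ be the positive generator of $H^2(\CP^1;\mathbb{Z})$, and let $x_0$ and $x_\infty$ be Poincar\'e dual to the zero section and the section at infinity. Then
\begin{equation}\label{relations}
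y^2=0,\qquad x_0x_\infty=0,\qquad x_\infty-x_0=y+e,\qquad c_1(\VV)=x_0+x_\infty+2y.
\end{equation}
It follows that $(x_0+x_\infty)^2=2ye+e^2$ and $\pi_*(c_1(\VV)^3)=4e$. Therefore
\begin{equation}\label{sixth}
\kappa(P(L))=\tfrac16\,c_1(L).
\end{equation}
A hermitian connection on $L$ with Chern form $\theta$ induces a connection on $P(L)$. Its curvature is $\theta$ multiplied by a fixed function on $F$, namely a normalized Hamiltonian of the circle action.

Now let $J$ be an almost complex structure on $M$ and let $I$ be a compatible complex structure on $\VV$. Each connection determines an almost complex structure on $P$, given by $I$ on $\VV$ and by the lift of $J$ on the horizontal spaces. If the connection is the graph of $A\colon\HH\to\VV$ with respect to a reference splitting, this structure is
$$J^B=\begin{pmatrix}I&B\\0&J\end{pmatrix},\qquad B=AJ-IA,\qquad BJ=-IB.$$
This is the triangular form used in \cite{albers-frauenfelder}. The same construction applies to fibre products, and it leads to the following criterion.

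\begin{prop}\label{criterion}
Let $(M,J)$ be a closed almost complex manifold and let $P_1,\dots,P_m$ be $F$-bundles over $M$ with connections. Let $\eta$ be a closed two-form on $M$ with
$$[\eta]=c_1(TM,J)+\sum_i\kappa(P_i).$$
Assume that $\eta+\sum_iR_i(p_i)$ tames $J$ for each point $(p_1,\dots,p_m)$ of $X=P_1\times_M\cdots\times_MP_m$. Then $\omega=\eta+\sum_i\tau_i$ tames $J^B$, and $(X,\omega)$ is Fano.
\end{prop}

\begin{prop}\label{flat}
There is a multiple $g$ of three such that, for a line bundle $L$ of degree one on the closed oriented surface $\Sigma_g$ of genus $g$, the bundle $P(L)$ is isomorphic to an $F$-bundle with a flat connection.
\end{prop}

These two statements already show the mechanism. Let $X$ be the fibre product of $k$ copies of $P(L)\to\Sigma_g$. For $B=0$ the product of the zero sections contains holomorphic copies of $\Sigma_g$ of Chern number $2-2g-k$. For the flat connection, on the other hand, we may take for $\eta$ any area form of total area $2-2g+k/6$. So once the normal bundle is negative enough, namely for $k>12(g-1)$, the manifold $X$ is Fano. This has no algebraic counterpart, because the relative anticanonical class of a smooth projective family over a curve is never ample \cite{kmm}.

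A flat bundle needs a large fundamental group. To get rid of it we pass to a four-dimensional base and allow a little curvature. For a two-form $\beta$ on a Riemannian manifold we denote by $|\beta|$ the maximum of $\beta$ on pairs of unit vectors.

\begin{fed}
A \emph{base} is a closed connected symplectic four-manifold $(M,\Omega)$ with a compatible almost complex structure $J$ and the following data.
\begin{description}
\item[(i)] Two $F$-bundles $P_1,P_2$ with connections such that $[\Omega]=\kappa(P_1)+\kappa(P_2)$ and $|R_1|,|R_2|\le\frac14$ everywhere, with respect to the metric $\Omega(\cdot,J\cdot)$.
\item[(ii)] Four hermitian line bundles $L_1,\dots,L_4$ with connections whose first Chern classes satisfy
\begin{equation}\label{marking}
e_1^2=e_2^2=-e_3^2=-e_4^2\neq0,\qquad e_ae_b=0\quad\text{for }a\neq b.
\end{equation}
\end{description}
The base is \emph{bounded by $C$} if the Chern forms $\theta_a$ of the $L_a$ and some representative $\eta_0$ of $c_1(TM,J)$ have norm at most $C$ everywhere.
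\end{fed}

\begin{prop}\label{bases}
There is a constant $C$ with the following property. For each finitely presented group $\Gamma$ there are bases bounded by $C$ with $\pi_1(M)\cong\Gamma$ and arbitrarily large Euler characteristic.
\end{prop}

The bundles $P_1$ and $P_2$ will make the total space Fano. The line bundles $L_a$ serve only to keep it from being K\"ahler.

\begin{prop}\label{hodge}
Let $M$ be a base and let $X$ be the fibre product of $P(L_1),\dots,P(L_4)$ and finitely many further $F$-bundles over $M$. Then for no $l\ge0$ is the graded ring $H^*(X\times(\CP^1)^l)$ isomorphic to the cohomology ring of a compact K\"ahler manifold.
\end{prop}

Together these propositions give our main result.

\begin{thm}\label{main}
There is an integer $n_0$ such that the following holds for each $n\ge n_0$ and each finitely presented group $\Gamma$. There are infinitely many pairwise non-homotopy equivalent closed connected symplectic Fano manifolds of dimension $2n$ with fundamental group $\Gamma$, none of which has the real cohomology ring of a compact K\"ahler manifold.
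\end{thm}

\begin{cor}
In each dimension $2n\ge2n_0$ there are infinitely many homotopy types of simply connected symplectic Fano manifolds which contain no compact K\"ahler manifold.
\end{cor}

\section{Proofs}

\subsection{Proof of Proposition~\ref{criterion}}

The vertical space of $X\to M$ is the direct sum of the $\VV_i$. The horizontal space consists of the tuples of horizontal lifts of a tangent vector of $M$. These two spaces are $J^B$-invariant and $\omega$-orthogonal. On the first one $\omega$ is the sum of the fibre forms, and on the second one it is $\eta+\sum R_i(p_i)$. Hence the closed form $\omega$ tames $J^B$ and is symplectic. By (\ref{kappa}),
$$c_1(TX,J^B)=c_1(TM,J)+\sum_ic_1(\VV_i)=c_1(TM,J)+\sum_i\kappa(P_i)+\sum_i[\tau_i]=[\omega].$$
Thus $(X,\omega)$ is Fano. \hfill$\square$

\subsection{Proof of Proposition~\ref{flat}}

The circle action is a loop $\gamma$ in $\mathrm{Ham}(F)$. Banyaga \cite{banyaga} proved that the universal cover of the Hamiltonian group of a closed connected symplectic manifold is perfect. So there is a tuple of smooth paths
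$$\mathbf{a}(s)=\big(a_1(s),b_1(s),\dots,a_g(s),b_g(s)\big),\qquad s\in[0,1],$$
in $\mathrm{Ham}(F)$, starting at the identity and constant near both ends, such that
$$c(s)=\prod_{i=1}^g[a_i(s),b_i(s)]$$
is a loop homotopic to $\gamma$. After appending constant paths, $g$ is a multiple of three.

Since $c(1)=\mathrm{id}$, the tuple $\mathbf{a}(1)$ defines a representation of $\pi_1(\Sigma_g)$ and hence a flat $F$-bundle. Bundles over $\Sigma_g$ with a connected structure group are classified by an element of the fundamental group of that group. For our flat bundle this element is $[c]$, up to a universal sign, see \cite{milnor}. Hence the bundle is isomorphic to $P(L)$ with $\deg L=\pm1$. We obtain the sign $+$ by starting with $\gamma^{-1}$ in place of $\gamma$ if necessary. \hfill$\square$

\subsection{Proof of Proposition~\ref{bases}}

We first construct a base on a product of two surfaces. Its bundles will be trivial on enough regions to allow the fundamental group to be killed by surgery.

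A \emph{piece} is a compact connected oriented surface with exactly one boundary circle. Let $d$ be the integer from Lemma~\ref{block} and let $r=1500$. Let $u_1,v_1,\dots,u_r,v_r$ be standard generators of $\pi_1(\Sigma_r)$. We consider the finite sets of words
$$\mathcal{A}_0=\{1,v_1,\dots,v_r\},\qquad\mathcal{A}_1=\{u_i,\ u_i^2,\ u_iu_ju_l:1\le i,j,l\le r\}.$$

\medskip\noindent
\textbf{Step 1: A family of flat bundles.}
Let $\Sigma$ be the closed surface obtained from a sphere with seven holes by gluing in the following seven pieces:
\begin{itemize}
\item $G_1,G_2,G_3$, of genus $g$;
\item $T_0,T_1,T_2$, of genus $3d(\#\mathcal{A}_0+\#\mathcal{A}_1)$;
\item $W$, of genus $r+3$.
\end{itemize}
Choose a piece $G\subset\Sigma$ of genus $3g$ which contains $G_1,G_2,G_3$ in its interior and misses the other four pieces. The group $\pi_1(G)$ is freely generated by three $2g$-tuples of standard generators, one for each $G_i$, and $\partial G$ is the product of the $3g$ commutators.

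Let $\bar{\mathbf{a}}(s)$ be the tuple $\mathbf{a}(s)$ written in reverse order. Its product of commutators is $c(s)^{-1}$. We define a smooth path of representations $\rho_t\colon\pi_1(G)\to\mathrm{Ham}(F)$ by
$$\rho_t=\begin{cases}
\big(\mathbf{a}(1),\ \bar{\mathbf{a}}(2t),\ \mathbf{a}(2t)\big)&0\le t\le\frac12,\\
\big(\mathbf{a}(2-2t),\ \bar{\mathbf{a}}(2-2t),\ \mathbf{a}(1)\big)&\frac12\le t\le1.
\end{cases}$$
Because $c(1)=\mathrm{id}$, each $\rho_t$ is trivial on $\partial G$. We extend it trivially to $\pi_1(\Sigma)$. Note that $\rho_0$ is trivial on $G_2$ and $G_3$, while $\rho_1$ is trivial on $G_1$.

The path $\rho_t$ defines an $F$-bundle
$$Q=\big(\widetilde\Sigma\times[0,1]\times F\big)/\pi_1(\Sigma)\longrightarrow\Sigma\times[0,1]$$
with a flat connection over each $\Sigma\times\{t\}$. It has a trivialization, compatible with these flat connections, over
$$\mathcal{Z}=\big((\Sigma\setminus\mathrm{int}\,G)\times[0,1]\big)\ \sqcup\ \big((G_2\sqcup G_3)\times\{0\}\big)\ \sqcup\ \big(G_1\times\{1\}\big).$$
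Using a partition of unity on $\Sigma$ we lift $\partial_t$ to a vector field on $Q$ which preserves the fibre forms and is the product lift outside $G$. This gives a connection on $Q$ which is the product connection over $\mathcal{Z}$. Its curvature vanishes on $T\Sigma$, so it has the form
$$R(p)=\beta(p)\wedge dt,\qquad\beta(p)\in T^*\Sigma,$$
with $\beta=0$ outside $G$.

Over $t=0$ the bundle $Q$ is the pull-back of the bundle of Proposition~\ref{flat} under a map $\Sigma\to\Sigma_g$ of degree one. By (\ref{sixth}) we have $\kappa(Q)=[\sigma]$, where $\sigma$ is an area form on $\Sigma$ of total area $\frac16$.

We need a good primitive for this identity. Choose a compatible complex structure and a hermitian connection on the vertical bundle of $Q$ which over $\mathcal{Z}$ are pulled back from $F$. If $\varrho$ is the resulting Chern form, then $\zeta=\frac1{24}\pi_*\varrho^3$ represents $\kappa(Q)$ and restricts to zero on $\mathcal{Z}$. Write
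$$\sigma=\zeta+d\mu\quad\text{on }\Sigma\times[0,1].$$
On each of the seven pieces $U$ fix a primitive $\lambda_U$ of $\sigma$ which is positive on $\partial U$. Then $\mu-\lambda_U$ is closed on $\mathcal{Z}\cap(U\times[0,1])$. The restriction map $H^1(\Sigma)\to\bigoplus_UH^1(U)$ is an isomorphism. After adding a closed form to $\mu$ we may therefore assume that
\begin{equation}\label{primitive}
\mu-\lambda_U\text{ is exact on }\mathcal{Z}\cap(U\times[0,1])\text{ for each of the seven pieces }U.
\end{equation}

\medskip\noindent
\textbf{Step 2: A first base.}
Let $N\subset\Sigma$ be an annulus parallel to $\partial T_0$ and disjoint from $G$ and from the seven pieces. Choose coordinates $(s,\vartheta)$ on $N$ in which $\sigma=ds\wedge d\vartheta$. Let $\phi\colon\Sigma\to[0,1]$ be a smooth function which is $0$ on the side of $N$ containing $T_0$, is $1$ on the other side, depends only on $s$ in $N$, and is locally constant near $\partial N$. We set
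$$M_0=\Sigma\times\Sigma,\qquad\Omega=\sigma\oplus\sigma,\qquad f_1(z,z')=(z,\phi(z')),\qquad f_2(z,z')=(z',\phi(z)),$$
and $P_i=f_i^*Q$. With $\zeta_i=f_i^*\zeta$ and $\mu_0=f_1^*\mu+f_2^*\mu$ we have
\begin{equation}\label{class}
\Omega=\zeta_1+\zeta_2+d\mu_0.
\end{equation}
In particular $[\Omega]=\kappa(P_1)+\kappa(P_2)$.

The curvature of $P_1$ is $\beta\wedge d\phi$, where $\beta$ is supported in $G$ in the first factor and $d\phi$ is supported in $N$ in the second. For $P_2$ the two factors are interchanged. Choose a complex structure $j$ on $\Sigma$ compatible with $\sigma$, first on $G$. This fixes $\max|\beta|$. On the support of $d\phi$, which is disjoint from $G$, choose $j$ so that the metric is $\ell^2ds^2+\ell^{-2}d\vartheta^2$. Then $|d\phi|=O(1/\ell)$. For large $\ell$ and $J=j\oplus j$ we get $|R_1|,|R_2|\le\frac14$.

The intersection form on $H^2(T_0\times T_0,\partial;\mathbb{Z})$ contains two orthogonal hyperbolic planes, coming from $H^1(T_0,\partial;\mathbb{Z})^{\otimes2}$. So it contains four pairwise orthogonal classes of squares $2,2,-2,-2$. We realize them by hermitian line bundles $L_1,\dots,L_4$ on $M_0$ with connections which are trivialized outside $T_0\times T_0$. Now $M_0$ is a base.

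\medskip\noindent
\textbf{Step 3: Blocks.}
Consider the seven products
\begin{equation}\label{products}
G_1\times T_1,\quad G_2\times T_0,\quad G_3\times T_0,\quad T_0\times T_1,\quad T_1\times T_2,\quad T_2\times T_0,\quad W\times T_0
\end{equation}
and their mirror images under the interchange of the two factors. These fourteen sets are disjoint from each other and from $T_0\times T_0$. Both $f_1$ and $f_2$ map each of them into $\mathcal{Z}$. Hence on each such set $U\times U'$ all six bundles are trivialized together with their connections, and $\zeta_1=\zeta_2=0$. By (\ref{primitive}) the form $\mu_0-(\lambda_U+\lambda_{U'})$ is exact there.

For each product $U\times U'$ in (\ref{products}) choose disjoint pieces $S_1,\dots,S_p\subset U$ of genus three, where $3p$ is the genus of $U$, and a piece $T\subset U'$ of genus $d$. We call the sets $S_i\times T$ and their mirror images \emph{blocks}. In either case $S_i$ is the \emph{fibre} of the block.

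We make one exception. We discard the blocks in $W\times T_0$, but keep their mirror images. In their place we put the blocks
$$S(w)\times T(w),\qquad w\in\mathcal{A}_0\cup\mathcal{A}_1.$$
Here the $T(w)\subset T_0$ are disjoint pieces of genus $d$, and the $S(w)\subset W$ are the pieces of genus three from Lemma~\ref{slide}. All blocks are pairwise disjoint.

Fix a small $\varepsilon>0$. By Lemma~\ref{thin} we can move the fibres inside their pieces $U$, keeping their homotopy classes and keeping the blocks disjoint, so that $\lambda_U$ restricts on each fibre to $\varepsilon\lambda_S$ up to an exact form. Here $\lambda_S$ is the form fixed in Appendix~\ref{appA}, and for the $S(w)$ we apply the lemma to each $w$ separately. After changing $\mu_0$ by an exact form we have
$$\mu_0=\varepsilon\lambda_S+\lambda_T$$
on each block $S\times T$, where $\lambda_T$ is the restriction of $\lambda_{U'}$.

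For $\varepsilon$ small enough, Lemma~\ref{block} provides for each block a manifold $Y$ with a one-form $\mu_Y$ such that $d\mu_Y$ is symplectic and $(Y,\mu_Y)$ agrees with $(S\times T,\mu_0)$ near the boundary. Fix on $Y$ a compatible almost complex structure which agrees with $J$ near the boundary.

To \emph{operate} on a block means to replace it by $Y$. We extend the six bundles and their connections trivially over $Y$, the forms $\zeta_i$ by zero, $\mu_0$ by $\mu_Y$, and $\Omega$ by $d\mu_Y$. The Chern forms $f_i^*\varrho$ extend as pull-backs from $F$, so $\zeta_i$ still represents $\kappa(P_i)$. Equation (\ref{class}) continues to hold. The curvatures vanish over $Y$, and (\ref{marking}) is unaffected. Hence the result is again a base.

The same is true if we pass to a connected finite cover, pull back all data, and operate on some of the lifts which project diffeomorphically to blocks.

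Each operation increases the Euler characteristic by six. We claim that it divides the fundamental group by the normal closure of the group of the fibre. Indeed, $\pi_1(\partial(S\times T))$ surjects onto $\pi_1(S)\times\pi_1(T)$. By Lemma~\ref{block} its map to $\pi_1(Y)$ is the composition of this surjection with the projection to $\pi_1(T)$. The claim follows from van Kampen's theorem.

\medskip\noindent
\textbf{Step 4: The fundamental group.}
Let $M_1$ be obtained from $M_0$ by operating on all blocks except the $S(w)\times T(w)$ with $w\in\mathcal{A}_1$. The mirror blocks kill the second factor of $\pi_1(\Sigma)\times\pi_1(\Sigma)$. In the first factor the blocks in the first six products of (\ref{products}) kill the group of $\Sigma\setminus\mathrm{int}\,W$. The block for $w=1$ then leaves $\pi_1(\Sigma_r)$, and the blocks for $w=v_i$ kill the $v_i$. Hence $\pi_1(M_1)$ is the free group on $u_1,\dots,u_r$. For $w\in\mathcal{A}_1$, both the remaining block $S(w)\times T(w)$ and its fibre have image $\langle w\rangle$ in $\pi_1(M_1)$, up to conjugation.

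Given $\Gamma$, take a cover of the bouquet of $r$ circles as in Lemma~\ref{bouquet}, say of degree $D$. Let $\widetilde M\to M_1$ be the cover belonging to the same subgroup. Each closed lift of a word $w\in\mathcal{A}_1$ determines a diffeomorphic lift of $S(w)\times T(w)$, and operating on it kills the conjugacy class of that closed lift. We operate on the blocks belonging to the closed lifts selected in Lemma~\ref{bouquet}. The result is a base $M$ with $\pi_1(M)\cong\Gamma$ and
$$\chi(M)\ge D\,\chi(M_1)\ge D\,\chi(\Sigma)^2.$$
Here $D$ can be taken arbitrarily large.

It remains to bound these bases. Let $\eta_0$ be the Chern form of the canonical hermitian connection of $(M,\Omega,J)$. It depends only locally on $\Omega$ and $J$. Near each point, $M$ with all its data is isomorphic to an open subset of $M_0$ or of one of the finitely many compact manifolds $Y$. These were chosen before $\Gamma$ and $D$. So $|\eta_0|$ and the $|\theta_a|$ are bounded by a constant $C$ which depends on neither. \hfill$\square$

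\subsection{Proof of Proposition~\ref{hodge}}

Write $X'=X\times(\CP^1)^l$. Pull-back embeds $H^*(M)$ into the cohomology of any fibre product of $F$-bundles, because $\pi_*(c_1(\VV)^2)=8$ for each factor. Thus the $e_a$ are linearly independent in $H^2(X')$ and satisfy (\ref{marking}) there.

Suppose that $H^*(X')$ is the cohomology ring of a compact K\"ahler manifold of complex dimension $n$. Multiplication by $i(p-q)$ on $H^{p,q}$ defines a derivation $\delta$ of the real algebra $H^*(X')$. It has no non-zero real eigenvalue, and its kernel in degree two consists of the real $(1,1)$-classes.

We show that $\delta e=0$ for $e=e_a$. Omitting the factor $P(L_a)$ from $X'$ gives a manifold $Z$ with
$$X'=\mathbb{P}(E\oplus\C)\to Z\times\CP^1.$$
The relations (\ref{relations}) hold, and $1,y,x_\infty,yx_\infty$ is a basis of $H^*(X')$ over $H^*(Z)$.

Multiplication by $y+e$ is injective on $H^2(Z\times\CP^1)$. Indeed, let $t\in\R$ and $v\in H^2(Z)$ satisfy
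$$0=(y+e)(ty+v)=y(v+te)+ev.$$
Then $v=-te$ and $te^2=0$, so $t=0$ and $v=0$.

Apply $\delta$ to $x_0x_\infty=0$ and restrict to the zero section, on which $x_\infty=0$ and $x_0=-(y+e)$. By the injectivity just shown, $\delta x_\infty$ restricts to zero there. So it is a real multiple of $x_\infty$, and therefore $\delta x_\infty=0$. Restriction to the section at infinity gives $\delta x_0=0$ in the same way. Finally $y^2=0$ gives $y\,\delta y=0$. In view of the basis above, $\delta y$ is a real multiple of $y$ and hence zero. We conclude that $\delta e=\delta(x_\infty-x_0-y)=0$.

So $e_1,\dots,e_4$ are real $(1,1)$-classes. If $h$ is a K\"ahler class, the Hodge index theorem says that the form $(v,v')\mapsto\int vv'h^{n-2}$ on real $(1,1)$-classes is nondegenerate with exactly one positive direction. By (\ref{marking}) its matrix on $e_1,\dots,e_4$ is $\mathrm{diag}(c,c,-c,-c)$ for some $c\in\R$. Hence it is positive semidefinite on a plane, which is impossible. \hfill$\square$

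\subsection{Proof of Theorem~\ref{main}}

Let $M$ be one of the bases from Proposition~\ref{bases}. Let $X$ be the fibre product of $k$ copies of $P_1$, $k$ copies of $P_2$, and the four bundles $P(L_a)$. We set
$$\eta=k\Omega+\eta_0+\tfrac16\sum_{a=1}^4\theta_a.$$
By (\ref{sixth}) and the definition of a base, $\eta$ lies in the class required in Proposition~\ref{criterion}. The curvature of $P(L_a)$ has norm at most $c_F|\theta_a|$, where $c_F$ depends only on $F$. For a unit vector $v\in TM$ the value of $\eta+\sum R_i(p_i)$ on $(v,Jv)$ is therefore at least
$$k-2k\cdot\tfrac14-C-4C\big(\tfrac16+c_F\big).$$
We fix $k$ so that this number is positive. The choice depends only on $C$, and hence not on $\Gamma$ or $M$.

By Proposition~\ref{criterion} the manifold $X$ is Fano. Its dimension is $2n_0$ with $n_0=4k+10$. For $n\ge n_0$ the product $X\times(\CP^1)^{n-n_0}$ is Fano of dimension $2n$. Since $F$ is simply connected, its fundamental group is $\pi_1(M)\cong\Gamma$. Its Euler characteristic is $4^{2k+4}\,2^{n-n_0}\chi(M)$, which takes infinitely many values as $M$ varies. By Proposition~\ref{hodge} its cohomology ring is not that of a compact K\"ahler manifold. \hfill$\square$

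\appendix

\section{Lefschetz blocks}\label{appA}

A \emph{Liouville form} on a piece is a primitive of a positive area form which is positive on the boundary. Let $S$ be a piece of genus three. We fix a Liouville form $\lambda_S$ on $S$ whose integral over some non-separating simple closed curve vanishes. This can be arranged by adding a closed form supported in the interior.

\begin{lemma}\label{block}
There are a piece $T$ of some genus $d\ge1$ and a Lefschetz fibration $\pi\colon Y\to T$ with fibre $S$, identified with $S\times T\to T$ near $\partial Y$, with the following properties.
\begin{description}
\item[(i)] The map $\pi$ induces an isomorphism $\pi_1(Y)\to\pi_1(T)$, and $\chi(Y)=\chi(S\times T)+6$.
\item[(ii)] Let $\lambda_T$ be a primitive of a positive area form on $T$. For each sufficiently small $\varepsilon>0$ there is a one-form $\mu_Y$ on $Y$ which equals $\varepsilon\lambda_S+\lambda_T$ near $\partial Y$ and for which $d\mu_Y$ is symplectic.
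\end{description}
\end{lemma}

\noindent\textbf{Proof: }
Choose six non-separating simple closed curves in $S$ representing standard generators of $\pi_1(S)$. The mapping class group of $S$ relative to its boundary is perfect, see \cite{korkmaz}. So the product of the right-handed Dehn twists about the six curves is a product of $d$ commutators for some $d\ge1$. This relation defines a Lefschetz fibration $Y\to T$ with these six vanishing cycles which is a product near $\partial Y$. The sequence
$$\pi_1(S)\to\pi_1(Y)\to\pi_1(T)\to1$$
is exact, and the first map kills the vanishing cycles. Each of the six critical points adds one to the Euler characteristic. This proves (i).

For (ii) we use Thurston's patching argument \cite{thurston}. By \cite[Section 1]{seidel}, an embedded circle in $S$ on which $\lambda_S$ is exact is the vanishing cycle of an exact Lefschetz fibration over a disc with a single critical point. This model carries a one-form which equals $\lambda_S$ near the boundary of the fibres. Its differential is positive on the fibres away from the critical point and K\"ahler near the critical point, where the projection is holomorphic. Any two non-separating curves in $S$ differ by a diffeomorphism which is the identity near $\partial S$. So we may use this model for $Y$ near each of the six critical values.

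Near a regular value we pull back $\lambda_S$ by a local trivialization which extends the given one near $\partial S$. Near $\partial T$ we use the given trivialization. We patch these one-forms by a partition of unity on $T$, using only one of them near each critical value and near $\partial T$. The resulting form $\Theta$ equals $\lambda_S$ near $\partial Y$. Its differential is positive on the fibres away from the critical points and K\"ahler near them.

Put $\mu_Y=\varepsilon\Theta+\pi^*\lambda_T$. Then
$$(d\mu_Y)^2=\varepsilon^2(d\Theta)^2+2\varepsilon\,d\Theta\wedge\pi^*d\lambda_T.$$
Near the critical points the first term is positive and the second is non-negative. On the compact remainder the second term is positive and dominates for small $\varepsilon$. \hfill$\square$

\begin{lemma}\label{thin}
Let $U$ be a piece with a Liouville form $\lambda_U$, and let $S_1,\dots,S_p$ be disjoint copies of $S$ in its interior. For each sufficiently small $\varepsilon>0$ there is an embedding $\psi\colon\bigsqcup S_i\to\mathrm{int}\,U$, homotopic to the inclusion, such that $\psi^*\lambda_U-\varepsilon\lambda_S$ is exact on each $S_i$.
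\end{lemma}

\noindent\textbf{Proof: }
Extend the area forms $d\lambda_S$ to an area form on $U$. Since $H^1(U)\to\bigoplus H^1(S_i)$ is onto, it has a primitive $\lambda'$ which equals $\lambda_S$ on each $S_i$. By Stokes' theorem $\int_{\partial U}\lambda'>0$. After adding an exact form supported near $\partial U$, the form $\lambda'$ is therefore Liouville.

Liouville forms on a piece form a convex set, so $\lambda'$ and $\lambda_U$ are Liouville homotopic. By \cite[Proposition 11.8]{cieliebak-eliashberg} there is a diffeomorphism of the completions, isotopic to the identity, which pulls $\lambda_U$ back to $\lambda'$ up to an exact form. Compose it with the Liouville flow of $\lambda_U$ for time $\log\varepsilon$. For small $\varepsilon$ the composition maps the $S_i$ into the interior of $U$, and its restriction to them is the required embedding. \hfill$\square$

\section{Groups from a bouquet}

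Let $W$ be a piece of genus $r+3$ and let $S(1)\subset W$ be a piece of genus three. Collapsing $S(1)$ and $\partial W$ to points gives a surjection $q\colon\pi_1(W)\to\pi_1(\Sigma_r)$.

\begin{lemma}\label{slide}
For each $w\in\pi_1(\Sigma_r)$ there is a piece $S(w)\subset W$ of genus three such that $q(\pi_1(S(w)))$ is conjugate to $\langle w\rangle$.
\end{lemma}

\noindent\textbf{Proof: }
Regard $W$ as the upper boundary of a three-manifold obtained by attaching a one-handle to $W'\times[0,1]$. Here $W'$ is a piece of genus $r+2$, and the one-handle provides one of the three handles of $S(1)$. The three-manifold has fundamental group $\pi_1(W')*\langle t\rangle$, and $q$ factors through this group with $t\mapsto1$. The image of $\pi_1(S(1))$ in it is generated by $t$ and by elements of $\pi_1(W')$ which $q$ kills.

Choose $\tilde w\in\pi_1(W')$ mapping to $w$. Sliding one foot of the handle along $\tilde w$ gives a diffeomorphism of the three-manifold which preserves $W$, acts trivially on $\pi_1(W')$, and sends $t$ to $t\tilde w$. Let $S(w)$ be the image of $S(1)$. \hfill$\square$

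\begin{lemma}\label{bouquet}
Let $\Gamma$ be finitely presented, and consider a bouquet of $r=1500$ circles $u_1,\dots,u_r$. It has connected finite covers of arbitrarily large degree with the following property. Attaching discs along suitable closed lifts of the words $u_i$, $u_i^2$ and $u_iu_ju_l$ gives a complex with fundamental group $\Gamma$.
\end{lemma}

\noindent\textbf{Proof: }
Take a closed connected Riemannian four-manifold with fundamental group $\Gamma$ and a maximal $\epsilon$-separated subset $V$ of it. For small $\epsilon$ the open $\epsilon$-balls around the points of $V$ are convex and form a good cover. So its nerve $K$ is connected and has fundamental group $\Gamma$. Moreover $\#V\to\infty$ as $\epsilon\to0$.

The balls of radius $\epsilon/2$ around the neighbours of a vertex are disjoint and lie in a ball of radius $5\epsilon/2$. Since $5^4=625$, each vertex has fewer than $700$ neighbours when $\epsilon$ is small. We can therefore colour the edges of $K$ with $r$ colours so that edges with a common vertex have different colours.

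Let $u_i$ act on $V$ by interchanging the two endpoints of each edge of colour $i$ and fixing all other vertices. This transitive action defines a cover of the bouquet of degree $\#V$. It is obtained from the one-skeleton of $K$ by doubling each edge and adding loops at the vertices. The loops are closed lifts of words $u_i$, and the doubled edges are closed lifts of words $u_i^2$. After attaching discs along all of these we recover the one-skeleton of $K$ up to homotopy. The boundary of each triangle of $K$ is then represented by a closed lift of a word $u_iu_ju_l$. Attaching discs along these lifts gives a complex with fundamental group $\pi_1(K)\cong\Gamma$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{albers-frauenfelder} P.~Albers, U.~Frauenfelder, \emph{Bubbles and Onis}, arXiv:1412.4360.

\bibitem{banyaga} A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).

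\bibitem{campana} F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem{cieliebak-eliashberg} K.~Cieliebak, Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59 (2012).

\bibitem{ekkos} H.~Endo, M.~Korkmaz, D.~Kotschick, B.~Ozbagci, A.~Stipsicz, \emph{Commutators, Lefschetz fibrations and the signatures of surface bundles}, Topology 41 (2002).

\bibitem{entov} M.~Entov, \emph{Commutator length of symplectomorphisms}, Comment. Math. Helv. 79 (2004).

\bibitem{fine-panov1} J.~Fine, D.~Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010).

\bibitem{fine-panov2} J.~Fine, D.~Panov, \emph{The diversity of symplectic Calabi--Yau 6-manifolds}, J. Topol. 6 (2013).

\bibitem{floer} A.~Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. 120 (1989).

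\bibitem{gompf} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem{gls} V.~Guillemin, E.~Lerman, S.~Sternberg, \emph{Symplectic fibrations and multiplicity diagrams}, Cambridge University Press (1996).

\bibitem{kmm} J.~Koll\'ar, Y.~Miyaoka, S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{korkmaz} M.~Korkmaz, \emph{Low-dimensional homology groups of mapping class groups: a survey}, Turkish J. Math. 26 (2002).

\bibitem{mcduff-salamon} D.~McDuff, D.~Salamon, \emph{Introduction to symplectic topology}, third edition, Oxford University Press (2017).

\bibitem{milnor} J.~Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. 32 (1958).

\bibitem{ohta-ono} H.~Ohta, K.~Ono, \emph{Notes on symplectic 4-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996).

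\bibitem{panov-petrunin} D.~Panov, A.~Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. 22 (2012).

\bibitem{polterovich} L.~Polterovich, \emph{Hamiltonian loops and Arnold's principle}, in: Topics in singularity theory, Amer. Math. Soc. Transl. Ser. 2, 180 (1997).

\bibitem{reznikov} A.~Reznikov, \emph{Symplectic twistor spaces}, Ann. Global Anal. Geom. 11 (1993).

\bibitem{seidel} P.~Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem{thurston} W.~Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem{voisin} C.~Voisin, \emph{On the homotopy types of compact K\"ahler and complex projective manifolds}, Invent. Math. 157 (2004).

\bibitem{weinstein} A.~Weinstein, \emph{Fat bundles and symplectic manifolds}, Adv. Math. 37 (1980).

\end{thebibliography}

\end{document}
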